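# Zariski-dense surface subgroups of lattices in semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible lattice in a semisimple Lie group contains a Zariski-dense closed surface subgroup, unless the lattice is virtually free. The lattice may be uniform or not, arithmetic or not, and of any rank. For uniform lattices, and in rank one, the subgroup can be taken Anosov and nearly Fuchsian. In particular, every uniform lattice in $\mathrm{PSL}_n(\mathbb R)$ contains a Zariski-dense Hitchin subgroup, and every cusped hyperbolic manifold of dimension at least 3 contains a closed quasi-Fuchsian surface.

## 1. Introduction

Throughout, $G$ is a connected semisimple real Lie group with trivial centre and no compact factors. We view it as the identity component of the real algebraic group $\mathrm{Aut}(\mathfrak g)$. A *surface group* is the fundamental group of a closed orientable surface of genus at least 2.

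**Theorem A.** *Let $\Gamma<G$ be an irreducible lattice. Unless $G=\mathrm{PSL}_2(\mathbb R)$ and $\Gamma$ is non-uniform, $\Gamma$ contains a Zariski-dense surface subgroup.*

The excluded lattices are virtually free, so they contain no surface groups. If $G\ne\mathrm{PSL}_2(\mathbb R)$, then $\Gamma$ contains $\mathbb Z^2$ or has virtual cohomological dimension at least 3. The subgroup then has infinite index, so it is *thin*.

Call an $\mathfrak{sl}_2$-triple $(e,h,f)$ *even* if $\operatorname{ad}h$ has even eigenvalues, and *principal* if $\alpha(h)=2$ for every simple restricted root $\alpha$. Principal triples always exist: write $h=\sum r_\alpha\alpha^\vee$, choose triples $(e_\alpha,\alpha^\vee,f_\alpha)$, and put $e=\sum e_\alpha$ and $f=\sum r_\alpha f_\alpha$. They are even and have compact centralizer. The $\zeta$-Sullivan maps of [KLM], recalled in §2, generalize nearly round quasicircles.

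**Theorem B.** *Let $\Gamma<G$ be an irreducible lattice. Suppose that either*

- *$\Gamma$ is uniform and $(e,h,f)$ is an even triple with compact centralizer, or*
- *$G\neq \mathrm{PSL}_2(\mathbb R)$ has rank one and $(e,h,f)$ is principal.*

*Then for every $\zeta>0$, $\Gamma$ contains a Zariski-dense surface subgroup that is Anosov for the parabolic subgroup defined by $h$ and has a $\zeta$-Sullivan limit map.*

**Corollary C.** *(1) Every uniform lattice in $\mathrm{PSL}_n(\mathbb R)$ contains a Zariski-dense Hitchin surface subgroup.*

*(2) Every lattice in a rank one group other than $\mathrm{PSL}_2(\mathbb R)$ contains a Zariski-dense convex cocompact surface subgroup.*

### Previous results

For **uniform lattices**, surface subgroups were constructed by Kahn–Marković in $\mathrm{PSL}_2(\mathbb C)$ [KM1], by Hamenstädt in rank one apart from $\mathrm{SO}(2m,1)$ [Ha], and by Kahn–Rao in $\mathrm{SO}(2m,1)$ [KR]. Kahn–Labourie–Mozes [KLM] constructed Anosov surface subgroups with Sullivan limit maps under a *flip assumption*. It holds for complex groups and fails for split real groups, and they express the hope that it is unnecessary.

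Audibert [Au] found Hitchin subgroups in certain families of lattices. Recently Luo–Yu [LY] found non-Hitchin surface subgroups in all uniform lattices of $\mathrm{PSL}_n(\mathbb R)$ for $n\ge4$. They ask about $n=3$ and about Hitchin subgroups [LY, Question 1.2].

For **non-uniform lattices**, the case of $\mathrm{PSL}_2(\mathbb C)$ is due to Cooper–Long–Reid [CLR], and Kahn–Wright [KW] obtained nearly Fuchsian surfaces there. In $\mathrm{SO}(n,1)$ with $n\geq4$, Douba [Do] treated one commensurability class in each dimension. Edelman-Muñoz–Zshornack [EZ] treated all non-uniform arithmetic lattices, using surfaces with accidental parabolics. Surfaces without accidental parabolics in all cusped hyperbolic $n$-manifolds are listed as future work in [HRW]. In higher rank, thin surface subgroups were known in particular families, including $\mathrm{SL}_n(\mathbb Z)$ [LRT, Au, ADLM].

Theorem A settles all remaining cases, including the non-arithmetic non-uniform lattices. Theorem B removes the flip assumption for even triples. Corollary C answers both questions of Luo–Yu.

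### Method

We find a finite set $\mathcal W$ of closed curves such that every nearly geodesic closed curve can be capped off, at controlled cost, by a nearly Fuchsian surface whose remaining boundary lies in $\mathcal W$. The boundaries of nearly Fuchsian surfaces bounded by $\mathcal W$ generate a convex cone in $\mathbb R^{\mathcal W}$.

For each such surface $S$, a random construction shows that $-\partial S$ lies in the *closure* of this cone. A convex set that is dense in a finite-dimensional vector space is the whole space. So $-\partial S$ lies in the cone itself, and a cover of $S$ can be closed up. This convexity argument takes the place of the good pants homology of [KM2].

Several ideas are borrowed:

- Joining frames by mixing goes back to Margulis and to [KM1].
- The reflection $J$ appears in [KLM].
- Lemma 5.1 is a version of Bowen's argument [Bo].
- The first step of §4 adapts the umbrellas of [KW].
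- Reducing an error term to finitely many curves is inspired by Calegari–Walker [CW].
- §8 uses bending [JM].

No earlier surface subgroup theorem is used.

## 2. Framed surfaces

Fix a nonzero even triple. It defines an embedding $\mathrm{PGL}_2(\mathbb R)\subset\mathrm{Aut}(\mathfrak g)$. Put
$$H=\mathrm{PSL}_2(\mathbb R)\subset G,\qquad a_t=\exp(th/2),\qquad L=Z_G(h),\qquad J=\mathrm{diag}(1,-1).$$
Let $K_0=\mathrm{PSO}(2)$, and let $\iota\in K_0$ have order two. The element $J$ need not lie in $G$. It acts by $(-1)^k$ on the $2k$-eigenspace of $\operatorname{ad}h$, so **$J$ commutes with $L$**. It also commutes with $\iota$. Write $g^*=JgJ$.

Fix a left-invariant Riemannian metric $d$ on $G$ that is invariant under conjugation by $K_0$ and $J$. Let $B_\delta$ be the $\delta$-ball about $1$. The number $\delta$ is always small. Implied constants depend only on $G$, the triple and $\Gamma$, unless a subscript says otherwise. Identify $T^1\mathbb H^2$ with $H$, so that the geodesic flow is $v\mapsto va_t$.

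### Definitions

Let $S$ be a compact oriented hyperbolic surface with convex boundary. The boundary may be empty, and it is geodesic unless we say otherwise. Working on each component, regard $\tilde S\subset\mathbb H^2$ and $\pi_1S\subset H$. A *framing* of $S$ is a homomorphism $\rho:\pi_1S\to G$, the *holonomy*, together with a Borel map $F:T^1\tilde S\to G$ satisfying
$$F(\lambda vk)=\rho(\lambda)F(v)k\qquad(\lambda\in\pi_1S,\ k\in K_0).$$
The surface is *in $\Gamma$* if $\rho(\pi_1S)\subset\Gamma$. We identify $(\rho,F)$ with $(\gamma\rho\gamma^{-1},\gamma F)$ for $\gamma\in\Gamma$.

For $v$ based at $p$, put $u(p)=F(v)v^{-1}$ and $d_p(g,g')=d(gv,g'v)$. Neither depends on the choice of $v$. The metrics $d_p$ and $d_q$ are uniformly comparable when $p$ and $q$ are a bounded distance apart. If $u$ is constant, then $\rho$ is conjugate to the Fuchsian representation. We say that $S$ is

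- *$\delta$-rough* if $d_p(u(p),u(q))\le\delta$ whenever $d(p,q)\le1$;
- a *$\delta$-surface* if $u$ is locally Lipschitz and
$$\operatorname{Lip}(u):=\sup_p\limsup_{q\to p}\frac{d_p(u(p),u(q))}{d(p,q)}<\delta .$$

A $\delta$-surface is $O(\delta)$-rough.

A *curve* of length $T\geq1$ and holonomy $\gamma$ is a map $c:\mathbb R\to G$ with $c(t+T)=\gamma c(t)$, taken up to time shifts and the action of $\Gamma$. Writing $c(t)=u(t)a_t$, we define $\delta$-rough maps and *$\delta$-curves* as above. A *$\delta$-loop* is a curve for which $u$ is locally constant, apart from at most two jumps per period, each of size at most $\delta$.

The *reverse* of $c$ is $\bar c(t)=c(-t)\iota$. Its *$n$-fold cover* is the same map with period $nT$. Two curves are *$\delta$-close* if they have the same length and holonomy and are pointwise within $\delta$.

Each geodesic boundary component, oriented with the surface on its left, gives a curve. A *collar* is an embedded collar of width 1. We use two kinds of gluing.

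- *Exact gluing.* Gluing $\delta$-surfaces along pairs of boundary curves $c,\bar c$ gives a $\delta$-surface, with no loss.
- *Rough gluing.* Glue $\delta$-rough surfaces along pairs $c,\bar c'$, where $c$ and $c'$ are $\delta$-close and each seam has a collar on at least one side. The result is $O(\delta)$-rough, since a unit segment crosses a bounded number of seams.

The *mirror* $S^*$ of $S$ is the reflected surface, with $\rho^*(\lambda^*)=\rho(\lambda)^*$ and $F^*(v^*)=F(v)^*$. The mirror of a $\delta$-surface is a $\delta$-surface. It is usually not in $\Gamma$.

### Shadowing and smoothing

Let $P^\pm$ be the parabolic subgroups defined by $\pm h$, and let $o^\pm\in G/P^\pm$ be the base points.

**Lemma 2.1.** *Let $c:\mathbb R\to G$ be $\delta$-rough. There is $g\in G$ with the following properties.*

1. *$c(t)\in g\,l(t)B_{O(\delta)}$, where $l(t)\in L$ and $l(t)^{-1}l(t+s)\in a_sB_{O(\delta)}$ for $0\le s\le1$.*
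2. *If $u$ is constant on $(t-r,t+r)$, then $c(t)\in gLB_{O(\delta e^{-r})}$.*
3. *If $c$ is a curve with holonomy $\gamma$, then $\gamma\ne1$, $g^{-1}\gamma g\in L$, and $gL$ depends only on $\gamma$.*
4. *If $c$ is a $\delta$-loop of length $T$, we can choose $g$ so that $g^{-1}\gamma g=a_T\exp Y$, with $Y\in\operatorname{Lie}(L)$ and $|Y|=O(\delta)$. Moreover $c$ is $O(\delta)$-close to its* straightening *$c_0(t)=ga_t\exp(tY/T)$.*

*Proof.* In exponential coordinates at $o^+$, the map $a_s$ is linear of norm at most $e^{-s}$. So the maps $c(t)^{-1}c(t+1)\in a_1B_{O(\delta)}$ uniformly contract a fixed ball about $o^+$, and they move $o^+$ by $O(\delta)$.

Hence there is a unique $\xi^+$ such that $c(t)^{-1}\xi^+$ lies in this ball for all large $t$. For every $t$, the point $c(t)^{-1}\xi^+$ is within $O(\delta)$ of $o^+$. Under the hypothesis of (2), it is within $O(\delta e^{-r})$. Reversing time gives $\xi^-$.

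The $G$-orbit of $(o^+,o^-)$ is open, with stabilizer $L$. So $(\xi^+,\xi^-)=g(o^+,o^-)$ for some $g$, and (1) and (2) follow. In (3), $\xi^+$ and $\xi^-$ are the attracting fixed points of $\gamma$ and $\gamma^{-1}$.

For (4), let $r(t)$ be the distance from $t$ to the nearest jump. By (2) we can take $l(t)^{-1}l(t+1)\in a_1B_{O(\delta e^{-r(t)})}$. These errors sum to $O(\delta)$ over a period, and $a_1$ is central in $L$. Normalizing $l(0)=1$, we get $c(t)\in ga_tB_{O(\delta)}$ on $[0,T]$, which gives (4). ∎

Let $\xi_0:\partial\mathbb H^2\to G/P^+$ be the $H$-equivariant circle. Up to a constant factor in $\zeta$, a map $\xi:\partial\mathbb H^2\to G/P^+$ is *$\zeta$-Sullivan* if for each $v\in H$ there is $g\in G$ such that $x\mapsto g^{-1}\xi(vx)$ is uniformly within $\zeta$ of $\xi_0$.

**Corollary 2.2.** *The holonomy of a closed connected $\delta$-surface is injective and has an equivariant $O(\delta)$-Sullivan map.*

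*Proof.* Injectivity is Lemma 2.1(3), applied along closed geodesics. Send the forward endpoint of $v$ to the point $\xi^+$ of the path $F(va_t)$. By the uniqueness of $\xi^+$, this defines an equivariant map $\xi$. Apply the estimate for $\xi^+$ to all vectors $vk$ with $k\in K_0$. It shows that $F(v)^{-1}\xi(vx)$ is within $O(\delta)$ of $\xi_0(x)$ for all $x$. ∎

**Lemma 2.3.** *Let $S$ be $\delta$-rough. Suppose $\operatorname{Lip}(u)\le\delta$ within distance 1 of a union $\partial_0$ of boundary components. Then $u$ can be changed by $O(\delta)$, keeping $\rho$ and $u|_{\partial_0}$, so that $S$ becomes an $O(\delta)$-surface.*

*Proof.* Extend $u$ to the 1-neighbourhood of $\tilde S$ by nearest-point projection. Let $k(p,q)$ be a smooth radial probability kernel of radius $1/2$. Define $\hat u(p)$ as the solution near $u(p)$ of
$$\int k(p,q)\log\big(\hat u(p)^{-1}u(q)\big)\,dq=0 .$$
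This equation is invariant under left and right translations. To study it at a given point, we may therefore assume that $p$ is the base point and $u(p)=1$. The implicit function theorem gives a unique small solution, which is $O(\delta)$ and has derivative $O(\delta)$. Uniqueness makes $\hat u$ equivariant.

Now use $u\exp(\chi\log(u^{-1}\hat u))$, where $\chi=\min\{1,2\,d(\cdot,\partial_0)\}$. ∎

### Ladders

A *port* is a $C^{1,1}$ boundary circle of a framed surface in $\Gamma$, of length at least 1 and with geodesic curvature in $[0,2]$. A curve on its own also counts as a geodesic port. Mark points that cut the port into *arcs* of length in $[1/100,1/50]$. The outward unit normals at these points are the *stubs*.

A *$\delta$-connection* from $x\in G$ to $y\in G$ is a triple $(z,\ell,\gamma)$ with
$$z\in xB_\delta,\qquad \gamma\in\Gamma,\qquad za_\ell\in\gamma yB_\delta ,$$
where the length $\ell$ exceeds a large absolute constant.

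Take two ports with equally many stubs $v_j$ and $v'_j$, numbered in opposite senses. Take $\delta$-connections $(z_j,\ell_j,\gamma_j)$ from $F(v_j)$ to $F'(v_j')\iota$. For each $j$, attach a geodesic segment of length $\ell_j$, called a *rung*, which leaves along $v_j$ and arrives along $-v_j'$.

Two consecutive rungs and the two arcs between them form a closed path. Develop this path in $\mathbb H^2$. The two normal rays at the ends of an arc have ideal endpoints joined by a geodesic, whose distance from the arc lies between 3 and an absolute constant. Since the rungs are long, the developed path is a quasigeodesic, and near each arc its axis is very close to that geodesic.

Along a rung, the hyperbolic sine of the signed distance to the axis is a linear combination of $e^t$ and $e^{-t}$. It is $\asymp1$, with the same sign, at both ends. So the distance from the rung to the axis at parameter $t$ is
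$$\asymp e^{-t}+e^{t-\ell_j}.\tag{1}$$
The path and its axis therefore bound a strip, whose quotient is an annulus. These annuli fit together to form a hyperbolic surface attached to the two ports, the *ladder*. Its new, geodesic, boundary components are its *faces*. In the ladder, the ports have embedded collars of width 2.

We frame the ladder as follows. Within distance 1 of a port, let $u$ take its value at the nearest point of the port. Cut the rest along the normals from the midpoints of the arcs. This leaves one *band* around each rung. On the $j$-th band, let $u$ be the constant for which $F=z_ja_t$ along the rung. The band joins the lift $F$ to the lift $\gamma_jF'$, and this defines a holonomy in $\Gamma$.

**Lemma 2.4.** *Suppose the ports are $\delta$-rough. Then the ladder is $O(\delta)$-rough and its faces are $O(\delta)$-loops. Let $p$ be a point of a face, at distance $r$ from the ports. Then, in the universal cover, $u$ is constant within distance $r-O(1)$ of $p$, and $p$ is at distance $\gtrsim e^{-r}$ from every other boundary line.*

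*Proof.* All jumps between bands and collars have size $O(\delta)$ and occur a bounded distance from the ports. Each face meets two bands. The last assertion follows from (1). ∎

## 3. Heights and mixing

Until §8, $\Gamma$ is an irreducible lattice of one of three kinds.

- **(A)** $\Gamma$ is uniform, and $h$ is nonzero in every simple factor.
- **(B)** $\Gamma$ is non-uniform, and $G\ne\mathrm{PSL}_2(\mathbb R)$ has rank one.
- **(C)** $\Gamma=\mathrm{PSL}_2(\mathcal O_K)$ for a number field $K$ of degree at least 3.

In (B) the triple is principal, and in (C) it is the diagonal one. Let $X=\Gamma\backslash G$, and normalize Haar measure so that it induces a probability measure $\mu$ on $X$.

In (B) and (C), $G$ is a product of rank one groups $G_i$. Normalize their symmetric spaces $X_i$ so that $a_t$ has unit speed. Let $D_i$ be the volume growth exponent of $X_i$. It is an integer, equal to 1 only for $\mathbb H^2$. Put $D=\sum D_i$. Then $D\ge2$ in (B) and $D\ge3$ in (C).

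We use standard reduction theory (see [GR] for (B) and [PR, Ch. 4] for (C)). There are finitely many $\Gamma$-orbits of cusps $\xi=(\xi_i)\in\prod\partial X_i$. They carry $\Gamma$-equivariant functions $\mathrm{ht}_\xi=-\sum D_ib_{\xi_i}$, where the $b_{\xi_i}$ are Busemann functions, and the horoballs $\{\mathrm{ht}_\xi>0\}$ are disjoint. The function $\mathrm{ht}=\max(0,\sup_\xi\mathrm{ht}_\xi)$ is proper and Lipschitz on $X$. It satisfies $\mu\{\mathrm{ht}>s\}\lesssim e^{-s}$, and the injectivity radius is $\gtrsim e^{-O(\mathrm{ht})}$.

Put $V=e^{\mathrm{ht}/D}$. In (A), put $\mathrm{ht}=0$ and $V=1$. In all cases $V\in L^{3/2}(\mu)$. The *cost* of a curve is $\int_0^TV(c(t))\,dt$, and the cost of a connection is $\int_0^\ell V(za_t)\,dt$.

The flow $a_t$ is exponentially mixing ([KlM, §2.4]; see also [KS]). That is, for some $\kappa_0>0$ and some $L^2$ Sobolev norm $\mathcal S$,
$$\Big|\int\varphi(x)\psi(xa_t)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\lesssim e^{-\kappa_0t}\mathcal S(\varphi)\mathcal S(\psi).$$

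Given $\varepsilon>0$, fix a smooth probability density $\beta$ supported in $B_\varepsilon$, with $\beta(g^*)=\beta(g)$. Define
$$N_\ell(x,y)=\sum_{\gamma\in\Gamma}\int_G\beta(x^{-1}z)\,\beta(y^{-1}\gamma^{-1}za_\ell)\,dz .\tag{2}$$
This equals $\int_X\beta_x(z)\beta_y(za_\ell)\,d\mu(z)$, where $\beta_x(\Gamma z)=\sum_\gamma\beta(x^{-1}\gamma z)$. We have $\mathcal S(\beta_x)\lesssim_\varepsilon e^{O(\mathrm{ht}(x))}$. So there is $\kappa>0$ such that, for all large $\ell$,
$$|N_\ell(x,y)-1|\le e^{-\kappa\ell}\qquad\text{if }\ \mathrm{ht}(x),\mathrm{ht}(y)\le2\kappa\ell .\tag{3}$$
In particular, all pairs of points in a compact subset of $X$ have $\varepsilon$-connections of every sufficiently large length.

For large $R$, define the *random connection* from $x$ to $y$ as follows. Its length is the least $\ell\in\{R,R+1,\dots\}$ with $N_\ell(x,y)\ge1/2$. The pair $(z,\gamma)$ has as its density the integrand of (2) divided by $N_\ell(x,y)$.

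**Lemma 3.1.** *Let $x,y$ be independent with law $\mu$, and join them by the random connection. For every event $\mathcal E$,*
$$\mathbb E[\mathbf 1_{\mathcal E}\,\mathrm{cost}]\lesssim R\,\mathbb P(\mathcal E)^{1/3}+e^{-\kappa R/2}.$$

*Proof.* Integrating over $x$ and $y$ shows that the law of $z$, restricted to the event that the length equals $\ell$, is at most $2\mu$. The same then holds for $za_t$. By Hölder's inequality, this event contributes $O(\ell\,\mathbb P(\mathcal E,\ \text{length}=\ell)^{1/3})$. By (3), each length $\ell>R$ has probability $O(e^{-2\kappa\ell})$. Sum over $\ell$. ∎

## 4. Capping with finitely many curves

**Proposition 4.1.** *Given $0<\varepsilon\le\delta$, there are a finite set $\mathcal W$ of $\varepsilon$-curves in $\Gamma$ and a constant $A$ with the following property. For each $\delta$-loop $c$ in $\Gamma$ there is an $O(\delta)$-rough surface in $\Gamma$, called a* cap*, whose boundary consists of*

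- *four curves that are $O(\delta)$-close to $\bar c$, each with a collar;*
- *at most $A\cdot\mathrm{cost}(c)$ curves from $\mathcal W$, with $\operatorname{Lip}(u)<\varepsilon$ within distance 1 of them.*

*Proof.* **Step 1: leaving the cusps.** We construct an $O(\delta)$-rough annulus, possibly degenerate, with one boundary curve $O(\delta)$-close to $\bar c$. Its other boundary will be a port of length $O_\delta(\mathrm{cost}(c))$, along which $\mathrm{ht}\circ F=O_\delta(1)$.

In case (A) the curve $c$ itself will do. Otherwise let $c_0(t)=ga_t\exp(tY/T)$ be the straightening of $c$. Let $\Pi\subset\mathbb H^2$ be the half-plane to the right of the axis of $a_t$, with Fermi coordinates $(t,r)$. We regard $\mathbb H^2$ as totally geodesic in each $X_i$.

*Suppose first that $\mathrm{ht}(c_0(t))>1$ for all $t$.* Then $c_0$ lies in the horoball of one cusp $\xi$, and its holonomy fixes $\xi$. So each $\xi_i$ is an end of the axis of the holonomy in $X_i$. The function $\mathrm{ht}_\xi(c_0(t))$ is then affine and periodic, hence equal to a constant $b$. This is impossible in case (B).

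In case (C), put $u(t,r)=g\exp(tY/T)$. Here $\operatorname{Lip}(u)=O(\delta)$ on all of $\Pi$, because $Y$ has $d_{(t,r)}$-norm $O(\delta e^r)$ and $|dt|=1/\cosh r$. The value of $\mathrm{ht}_\xi$ at $(t,r)$ is $b-D\log\cosh r$. Take the region $\cosh r\le e^{b/D}$. Its outer boundary has length $Te^{b/D}$, as required.

*In the remaining case*, shift time so that $\mathrm{ht}(g)\le1$. We claim that for each cusp $\xi$ there are $m_\xi\in L\cap B_\delta$ and a set $E_\xi\subset\mathbb R$ of at most $D$ points, empty in case (B), such that on $\Pi$
$$\mathrm{ht}_\xi\big(gm_\xi\cdot(t,r)\big)\le\mathrm{ht}_\xi(ga_t)-Dr+2\min\Big\{r,\ \log^+\frac1{\operatorname{dist}(t,E_\xi)}\Big\}+O_\delta(1).\tag{4}$$

To see this, consider the ray $r\mapsto gm_\xi\cdot(t,r)$ in $X_i$. Let $\vartheta$ be the visual distance, seen from its initial point, between its endpoint and $\xi_i$. Along the ray, $b_{\xi_i}$ increases by $r-2\min\{r,\log^+(1/\vartheta)\}+O(1)$. We choose the components of $m_\xi$ to bound $\vartheta$ from below.

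- Suppose $D_i\ge2$. The $a_t$-orbits in $\partial X_i$, other than the two fixed points, form a compact Hausdorff space. The ideal boundary of $\Pi$ is one such orbit, and a fixed small rotation in $L\cap G_i$ moves it to a different one. One of these two orbits is a definite distance from the orbit of $g_i^{-1}\xi_i$, unless $g_i^{-1}\xi_i$ is a fixed point, in which case $\vartheta\gtrsim1$ anyway. So we can arrange $\vartheta\gtrsim_\delta1$ for all $t$.
- Suppose $D_i=1$. Either $\vartheta\gtrsim1$ for all $t$, or $\xi_i$ is the endpoint of the ray at some parameter $t_i$, and then $\vartheta\gtrsim\min\{1,|t-t_i|\}$. A translation in $L\cap G_i$ shifts $t_i$. So we can make the various $t_i$ differ by $\gtrsim\delta$.

Let $E_\xi$ be the set of the $t_i$. Each $t$ is very close to at most one of them, and (4) follows.

Since $\mathrm{ht}_\xi$ is concave, the set $\{t\in[0,T]:\mathrm{ht}(ga_t)>2\}$ is a disjoint union of intervals $I_\xi=\{t\in\mathbb R:\mathrm{ht}_\xi(ga_t)>2\}$. Keep those of length at least 1. Put $u(t,r)=gm_\xi$ when $t$ lies in such an $I_\xi$, and $u(t,r)=g$ for all other $t\in[0,T)$. Extend $u$ equivariantly.

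For a large constant $b_0=b_0(\delta)$, let
$$Q_\xi=\{p\in\Pi:\mathrm{ht}_\xi(gm_\xi p)\ge b_0\}.$$
This set is convex. By (4) it is compact, and it projects into $I_\xi$, far from the endpoints. If it is nonempty, add to it a perpendicular segment to the axis. Let $Q$ be the union of the axis, these enlarged sets, and their translates under $a_{T\mathbb Z}$.

Any two points of $Q$ are joined in $Q$ by a bounded number of geodesic segments. So the convex hull of $Q$ lies within $O(1)$ of $Q$. Let $C$ be the closed 1-neighbourhood of this hull in $\Pi$. Our annulus is $C/a_{T\mathbb Z}$, and its outer boundary has curvature in $[\tanh1,\coth1]$. We check the three required properties.

*Roughness.* Where $u$ jumps, $C$ has depth $O(1)$, provided $b_0$ is large. So the annulus is $O(\delta)$-rough.

*Height.* A point of the outer boundary lies outside $Q$ and within $O(1)$ of it. Its nearest point in $Q$ is not in the interior, relative to $\Pi$, of any $Q_\xi$ or translate. The height there is at most $b_0+O_\delta(1)$. Indeed, this is clear on the axis and on the frontier of $Q_\xi$. On an added segment, $\mathrm{ht}_\xi\geq b_0-O_\delta(1)>0$ by (4) and concavity, so no other horoball is met.

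*Length.* By (4), on the $O(1)$-neighbourhood of the enlarged $Q_\xi$ we have $t\in I_\xi$ and
$$e^r\lesssim_\delta V(ga_t)\big(1+\operatorname{dist}(t,E_\xi)^{-2/D}\big).$$
The singularity is integrable, because $D\ge3$ whenever $E_\xi\neq\emptyset$. Since $\log V$ is Lipschitz, the annulus has area $O_\delta(\mathrm{cost}(c))$. By Gauss–Bonnet, the same bound holds for the length of its outer boundary.

**Step 2: a compact family.** Join two copies of this annulus by a ladder. The stub frames lie in a compact subset of $X$ depending only on $\delta$. So we can use $\delta$-connections of one length $R_1$, independent of $c$, with $\delta/R_1$ much smaller than $\varepsilon$.

There are $O_\delta(\mathrm{cost}(c))$ faces. Each is an $O(\delta)$-loop of length $2R_1+O(1)$ that meets a fixed compact set. Their straightenings therefore lie in a compact family $\mathcal C$ of $O(\delta/R_1)$-curves in $\Gamma$, parametrized by $(\Gamma g,T,Y)$.

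**Step 3: a finite family.** For $c'\in\mathcal C$, build a ladder on two copies of $c'$ using $(\delta/R_1)$-connections, and smooth it by Lemma 2.3. We obtain an $\varepsilon$-surface $P(c')$, bounded by two copies of $\bar c'$ and by finitely many faces.

Every $c''\in\mathcal C$ near $c'$ has the same holonomy as $c'$ and nearly the same length. Using Fenchel–Nielsen coordinates, change the two port lengths of $P(c')$ to the length of $c''$, keeping the face lengths. Transport $F$ by a diffeomorphism that is $C^2$-close to an isometry and is isometric near the faces. If $c''$ is near enough to $c'$, the result is still an $\varepsilon$-surface with exactly the same faces. Its ports have collars and are $\delta$-close to $\bar c''$.

By compactness, finitely many surfaces $P(c')$ serve for all of $\mathcal C$. Let $\mathcal W$ be the set of their faces. Take two copies of the surface from Step 2, and attach one of these surfaces to each pair of corresponding faces by rough gluing. ∎

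## 5. Periodic approximation

**Lemma 5.1.** *Let $\varepsilon_0$ be small. Let $S$ be a connected $\varepsilon_0$-surface with nonempty boundary, not necessarily in $\Gamma$. Let $s_1,\dots,s_b$ be a basis of the free group $\mathbb F=\pi_1S$. For every $\eta>0$ there is a $\mu$-preserving right action of $\mathbb F$ on $X$, defined almost everywhere, with finite orbits and with $x\cdot s_j\in x\rho(s_j)B_\eta$ for all $j$.*

*Proof.* Form the graph on $X$ with a $j$-edge from $x$ to $x\rho(s_j)$. Let $\Omega=\{\mathrm{ht}\le b_1\}$, with $b_1$ large. Cut in half every edge whose head lies in $\Omega$, and call the resulting components *clusters*.

*Almost every cluster is finite.* In case (A) the clusters are single points. Otherwise, suppose the cluster of $\Gamma g$ is infinite. Then there is an infinite reduced word whose initial segments $w_n$ have all the $g\rho(w_n)$ in the horoball of a single cusp $\xi$. So $\mathrm{ht}_\xi(gF(va_t))$ is bounded below along some geodesic ray $va_t$ in $\tilde S$.

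By Lemma 2.1(1), the image of this ray in each $X_i$ follows a geodesic ray at speed $1+O(\varepsilon_0)$. Let $I$ be the set of $i$ for which it ends at $\xi_i$, and put $D_I=\sum_{i\in I}D_i$. For small $\varepsilon_0$, the lower bound on the height forces $D_I\ge D-D_I$. Hence $D_I\ge2$ in both cases (B) and (C).

The sphere of radius $r$ in $\tilde S$ is covered by $O(e^r)$ unit balls. So the set of endpoints in $\prod_{i\in I}\partial X_i$ of all rays $F(va_t)$ is covered by $O(e^r)$ products of shadows, each of measure $O_S(e^{-D_I(1-O(\varepsilon_0))r})$. This set is therefore null. As there are countably many cusps, the set of such $g$ is null.

*Regluing.* Partition $\Omega$ into finitely many cells of diameter less than $\eta$. Label both halves of a cut $j$-edge by $j$ and the cell of its head. The finite clusters fall into countably many labelled combinatorial types $\tau$. Let $|\tau|$ be the number of vertices of $\tau$, and let $m_\tau|\tau|$ be the measure of the union of the clusters of type $\tau$. Let $\partial\tau$ be the integer vector that counts, for each label, outgoing minus incoming half-edges. Invariance of $\mu$ gives $\sum m_\tau\partial\tau=0$, an absolutely convergent sum in a finite-dimensional space.

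Choose finitely many types in the support of $m$ whose vectors span all the $\partial\tau$ that occur. Truncate $m/2$ to a large finite set, and correct the small resulting error using the chosen types. This gives a finitely supported $m'$ with $0\le m'\le m$ and $\sum m'_\tau\partial\tau=0$, which accounts for at least a quarter of $\sum m_\tau|\tau|$. The equations are integral, so $m'$ is a nonnegative combination of nonnegative integer solutions.

Repeating this with $m-m'$, we write $m=\sum_kt_kn^{(k)}$, where each $n^{(k)}$ is a finitely supported nonnegative integer solution. Since $\mu$ has no atoms, we can accordingly group the clusters, in a measure-preserving way, into finite families whose half-edges balance. Within each family, join outgoing to incoming half-edges with the same label. This defines the action. ∎

## 6. Approximating the negative of a boundary

Fix $\varepsilon_0>0$, as small as we please, and small enough for Corollary 2.2 and Lemma 5.1. By Lemma 2.4 there is a constant $C_1\geq1$ with the following property: a ladder built with $3\varepsilon$-connections, on ports that are $2\varepsilon$-curves or $\varepsilon$-loops, has faces that are $C_1\varepsilon$-loops.

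Choose $\varepsilon$ so small that each bound $O(\varepsilon)$ below is less than $\varepsilon_0$. The implied constants in these bounds do not depend on any of the surfaces involved. Let $\mathcal W$ be given by Proposition 4.1 with $\delta=C_1\varepsilon$.

An *admissible surface* is an $\varepsilon_0$-surface in $\Gamma$ in which each boundary curve is identified with a cover of $w$ or of $\bar w$, for some $w\in\mathcal W$. Define $\partial S\in\mathbb Z^{\mathcal W}$ by counting an $n$-fold cover of $w$ as $n[w]$, and an $n$-fold cover of $\bar w$ as $-n[w]$. Let $\mathcal K\subset\mathbb R^{\mathcal W}$ be the convex cone generated by all these vectors.

**Proposition 6.1.** *If $S$ is admissible, then $-\partial S$ lies in the closure of $\mathcal K$.*

*Proof.* We may assume that $S$ is connected and has boundary. Choose stubs on $\partial S$. Cut $S$ into a disc $\mathcal D$ along disjoint proper arcs that avoid the stubs, and let $s_j$ be the dual basis of $\mathbb F=\pi_1S$. Let $R\to\infty$, and put
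$$\sigma=R^{-2},\qquad U=\Gamma B_\sigma\subset X,\qquad\theta=\mu(U)\asymp R^{-2\dim G}.$$
Constants in $O_S$ may depend on $S$ and $\varepsilon$, but not on $R$. We will find an element of $\mathcal K$ equal to $-2\theta\,\partial S+o(\theta)$.

**Step 1: random covers of $S$.** Apply Lemma 5.1 with $\eta=\sigma\theta$. Then modify the action of each $s_j$, making it the identity on $U$ and the first-return map on $X\setminus U$. The new action still preserves $\mu$ and has finite orbits.

Write $x\cdot s_j=x\,\alpha(x,s_j)$, where $\alpha(x,s_j)\in\rho(s_j)B_\eta$ at unmodified points. The modified points have measure at most $2\theta$. Because $\rho(s_j)\in\Gamma$, at a modified point both $x$ and $x\cdot s_j$ have lifts $\tilde x,\tilde y\in B_{O_S(\sigma)}$. There we put
$$\alpha(x,s_j)=\tilde x^{-1}\rho(s_j)\tilde y\in\rho(s_j)B_{O_S(\sigma)} .$$
Extend $\alpha$ to $\mathbb F$ by the rule $\alpha(x,\lambda\lambda')=\alpha(x,\lambda)\alpha(x\cdot\lambda,\lambda')$. For $x=\Gamma\tilde x$, define
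$$F_x(\lambda v)=\tilde x\,\alpha(x,\lambda)F(v)\qquad(\lambda\in\mathbb F,\ v\in T^1\mathcal D).$$
If $\hat S\to S$ is a finite cover whose group fixes $x$, then $F_x$ frames $\hat S$ with holonomy in $\Gamma$.

The jumps of $F_x$ across the sides of the discs are $O_S(\sigma)$. Interpolate them across fixed strips that avoid the stubs. This increases $\operatorname{Lip}(u)$ by $O_S(\sigma)$. The inequality $\operatorname{Lip}(u)<\varepsilon_0$ is strict, so for large $R$ the surface $(\hat S,F_x)$ is **still an $\varepsilon_0$-surface**. Its boundary curves are $2\varepsilon$-curves. We call it a *core*. If $x\in U$ and $\tilde x\in B_\sigma$, then $F_x$ has holonomy $\rho$ and is $O_S(\sigma)$-close to $F$.

**Step 2: blocks.** Choose $x,x'\in X$ independently with law $\mu$. Let $\hat S$ correspond to the kernel of the action of $\mathbb F$ on the union of their two orbits. Number the stubs cyclically on each boundary circle of $S$, and number their lifts to $\hat S$ compatibly.

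Join each boundary circle of $(\hat S,F_x)$ to the same circle of $(\hat S,F_{x'})$ by a ladder, pairing stub $j$ with stub $-j$. To choose a rung, multiply each of its two frames $F_x(v)$ and $F_{x'}(v')\iota$ on the right by a random element with density $\beta$. Then take the random connection between the perturbed frames. All these choices are independent.

If $x\in U$, use $F$ in place of $F_x$ along the ports, keep the same connections, and **delete that core**. Do likewise if $x'\in U$. All rungs are $3\varepsilon$-connections.

Call the result a *block*, and give it weight $1/\deg(\hat S\to S)$. Deleting a core exposes boundary of class $-\deg(\hat S\to S)\,\partial S$. So the expected weighted boundary exposed by deletion is
$$-2\theta\,\partial S.\tag{5}$$
The remaining boundary consists of faces, which are $C_1\varepsilon$-loops.

Construct *mirror blocks* in the same way from $S^*$, using the action of Lemma 5.1 with no modification and no deletion. Mirror blocks are in $\Gamma$, even though $S^*$ need not be.

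**Step 3: the law of a face.** The *type* of a face is the arc of $\partial S$ lying under its arc on the first core. This also determines the arc under its second arc. Each type occurs $\deg(\hat S\to S)$ times in a block, so the expected weighted distribution of the faces of a given type is a probability measure. Fix a type, and call this measure $\nu$. Let $\nu^*$ be the corresponding measure for mirror blocks.

We record a face by the following data, modulo $\Gamma$:

- the perturbed stub frames $x_0,x_1\in G$ at the ends of its first arc;
- the perturbed stub frames $y_0,y_1\in G$ at the ends of its second arc;
- the connections $(z_1,\ell_1,1)$ from $x_1$ to $y_1$, and $(z_0,\ell_0,\gamma)$ from $x_0$ to $y_0$.

These data determine the annulus of the face and its boundary curve, whose holonomy is $\gamma^{\pm1}$. The cost of the face is comparable to the sum of the costs of its two connections. For a signed measure $m$ on faces, put $\|m\|=\int\mathrm{cost}\;d|m|$.

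The cover $\hat S$ depends only on the orbits of $x$ and $x'$. So, conditionally on $\hat S$, the law of $(x,x')$ is invariant under $\mathbb F\times\mathbb F$. We may therefore compute $\nu$ using one fixed lift of each of the two arcs. In particular, $(\Gamma x_0,x_0^{-1}x_1)$ and $(\Gamma y_0,y_0^{-1}y_1)$ are independent under $\nu$.

Before perturbation, the first of these pairs has the form $(q,w(q))$, where $q$ has law $\mu$. Let $w\in G$ be the increment of $F$ between the two stubs of the arc. Then $w(q)$ is within $O_S(\sigma\theta)$ of $w$, except on a set of measure $O_S(\theta)$ inside a fixed compact set. On that set it is within $O_S(\sigma)$ of $w$. After perturbation, the density of the pair at $(q,a)\in X\times G$ is therefore
$$\int\beta(n)\,\beta\big(w(qn^{-1})^{-1}na\big)\,dn=p(a)+O_S(\sigma\theta),\qquad p(a):=\int\beta(n)\beta(w^{-1}na)\,dn .$$
It vanishes for $a$ outside a fixed compact set. Likewise, the second pair has density $p'(a)+O_S(\sigma\theta)$.

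Let $\bar\nu$ be the law of a face when the two densities are exactly $p$ and $p'$. Then $|\nu-\bar\nu|$ is at most $O_S(\sigma\theta)$ times the law for which both pairs are uniform on $X\times(\text{a compact set})$. Under that law, and also under $\bar\nu$, each $(\Gamma x_j,\Gamma y_j)$ has law $\mu\times\mu$. So Lemma 3.1 gives
$$\|\bar\nu\|=O(R),\qquad\|\nu-\bar\nu\|=O_S(\sigma\theta R).\tag{6}$$
The same holds for $\nu^*$ and the law $\bar\nu^*$ defined by the densities $a\mapsto p(a^*)$ and $a\mapsto p'(a^*)$.

**Step 4: reflection.** Let $gL$ be the coset that Lemma 2.1 attaches to the curve of a face. The involution $J_\gamma=gJg^{-1}$ depends only on $\gamma$, and it commutes with $\gamma$. Let $M$ act on the data of the face by applying
$$x\longmapsto J_\gamma\,x\,J$$
to each of the six frames.

For fixed $\gamma$, this map is an isometry of $G$. It commutes with right multiplication by $a_t$, and it replaces each of $x^{-1}x'$ and $x^{-1}\gamma^{-1}x'$ by its conjugate under $J$. It sends $glb$ to $glb^*$ for $l\in L$ and $b\in G$. So it moves the six frames a bounded distance, and it changes the cost by a bounded factor.

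Consider the faces whose four stub frames have height at most $2\kappa R$. By (3), they have $\ell_0=\ell_1=R$. On this set, the density of $\bar\nu$ with respect to counting measure times Haar measure on $\Gamma\backslash(\Gamma\times G^6)$ is
$$\frac{p(x_0^{-1}x_1)\,p'(y_0^{-1}y_1)\,\beta(x_0^{-1}z_0)\,\beta(y_0^{-1}\gamma^{-1}z_0a_R)\,\beta(x_1^{-1}z_1)\,\beta(y_1^{-1}z_1a_R)}{N_R(x_0,y_0)\,N_R(x_1,y_1)} .$$
The involution $M$ preserves the reference measure, and it carries the numerator for $\bar\nu^*$ exactly to the numerator for $\bar\nu$. The denominators are $1+O(e^{-\kappa R})$.

So, on the set where the four heights are at most $\kappa R$, the densities of $\bar\nu$ and $M_*\bar\nu^*$ have ratio $1+O(e^{-\kappa R})$. The complement of this set has $\bar\nu$-measure $O(e^{-\kappa R})$. Both are probability measures, so the complement also has $M_*\bar\nu^*$-measure $O(e^{-\kappa R})$. Lemma 3.1 gives $\|\bar\nu-M_*\bar\nu^*\|=O(Re^{-\kappa R/3})$. Together with (6),
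$$\|\nu-M_*\nu^*\|=O_S\big(\theta/R+Re^{-\kappa R/3}\big)=o(\theta).\tag{7}$$

The reflection also has a geometric meaning. Suppose a face has curve $c(t)$, with its annulus on the left. The mirror face with the reflected data has the mirror-image annulus, lying on the right of the curve $c^M(t)=J_\gamma c(t)J$. The curves $c$ and $c^M$ have the same length and holonomy, so the two faces can be glued. By Lemmas 2.1(2) and 2.4, at a point at distance $r$ from the ports,
$$d\big(c(t),c^M(t)\big)=O(\varepsilon e^{-r}).\tag{8}$$

**Step 5: gluing.** Partition the faces of each type into countably many Borel cells. Choose the cells so that faces in one cell have the same rung lengths and have $\varepsilon e^{-T}$-close curves, where $T$ is their common length. Assign to a mirror face the cell of its image under $M$.

Classify blocks and mirror blocks by the cover, the set of deleted cores, and the cell of each face. There are countably many classes. Choose a representative of each class, and give it the total weight of the class.

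The weighted total cost is finite. So we can keep finitely many representatives and make their weights rational, while changing (5) by $o(\theta)$. By (7), we can also ensure that
$$\sum_{\text{cells}}\big|\text{weight of faces}-\text{weight of mirror faces}\big|\cdot\mathrm{cost}=o(\theta).$$

Let $n$ be a common denominator of the weights. Take $n$ times its weight in copies of each representative. In each cell, glue faces to mirror faces for as long as possible. Take four copies of the result, and close the unmatched faces with the caps of Proposition 4.1. We obtain a framed surface $Z$ in $\Gamma$, bounded by covers of curves of $\mathcal W$ and of their reverses, with
$$\partial Z/4n=-2\theta\,\partial S+o(\theta).$$

**Step 6: $Z$ can be made admissible.** Let $Z'\subset Z$ be the union of the ladders and the caps. We claim that $Z'$ is $O(\varepsilon)$-rough, with a constant independent of $S$ and $R$.

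Consider a geodesic segment of length at most 1 in the universal cover of $Z'$. It crosses boundedly many seams of caps, because these have collars. It may cross many seams between matched faces. Suppose it crosses one at a point $p$ at distance $r$ from the ports.

By (8) and the choice of cells, $u$ jumps at $p$ by $O(\varepsilon e^{-r})$. By Lemma 2.4, the variation of $u$ from $p$ to the next seam is zero if $r$ is large, and is $O(\varepsilon)$ otherwise. In either case it is $O(\varepsilon e^{-r})$. By the same lemma, the distance from $p$ to the next seam is $\gtrsim e^{-r}$. So the numbers $e^{-r}$ sum to $O(1)$ along the segment, and the claim follows.

We have $\operatorname{Lip}(u)=O(\varepsilon)$ within distance 1 of $\partial Z'$. Lemma 2.3 therefore turns $Z'$ into an $O(\varepsilon)$-surface with the same boundary curves. Reattach the cores by exact gluing. The result is admissible, so $-\partial S+o(1)\in\mathcal K$. ∎

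## 7. Closed surfaces

**Theorem 7.1.** *Every connected admissible surface $S$ has a finite cover that is a framed subsurface of a closed $\varepsilon_0$-surface in $\Gamma$.*

*Proof.* By Proposition 6.1, the closure of $\mathcal K$ is a linear subspace of $\mathbb R^{\mathcal W}$. A convex set in finite dimensions has the same relative interior as its closure. Hence $\mathcal K$ equals that subspace, and $-\partial S\in\mathcal K$.

All the vectors involved are integral. So there are connected admissible surfaces $S_0=S,S_1,\dots,S_k$ and positive integers $n_i$ with $\sum n_i\,\partial S_i=0$.

Let $N$ be large and sufficiently divisible. Each $S_i$ has a finite cover in which every boundary curve is an $N$-fold cover of some $w$ or $\bar w$. To find one, cap each boundary curve of degree $m$ by a disc with a cone point of order $N/m$, and take a finite manifold cover of the resulting hyperbolic orbifold.

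With suitable multiplicities, these covers have equally many boundary curves over $w$ and over $\bar w$, for each $w$. Glue them exactly. ∎

**Theorem 7.2.** *In cases (A), (B) and (C), for every small $\varepsilon_0$ there is a closed connected $\varepsilon_0$-surface in $\Gamma$ with Zariski-dense holonomy. Given an $\varepsilon$-loop in $\Gamma$ with holonomy $\gamma_0$, we can require some simple closed geodesic to have a power of $\gamma_0$ as its holonomy.*

*Proof.* We first show that, for any $x,y\in G$, the elements $\gamma$ occurring in $\varepsilon$-connections from $x$ to $y$ are Zariski dense. Let $\varphi$ be a regular function that does not vanish identically on $G$. There is a finite expansion
$$\varphi(xba_\ell b'y^{-1})=\sum_ke^{k\ell}\varphi_k(b,b').$$
The top nonzero coefficient is bounded away from zero on a product of small open subsets of $B_\varepsilon$. By mixing, for every large $\ell$ some $\gamma\in\Gamma$ equals $xba_\ell b'y^{-1}$ with $(b,b')$ in this product. Then $\varphi(\gamma)\ne0$ if $\ell$ is large.

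Next, $\varepsilon$-loops exist: an $\varepsilon/2$-connection from a frame to itself gives one. Take the given loop, and pass to a cover with more than $\dim G+1$ stubs. Build a ladder on two copies of it, choosing the rungs one at a time.

Each rung after the first adds a generator to the holonomy group, and we may choose that generator from a Zariski-dense set. Let $\mathfrak s$ be the Lie algebra of the Zariski closure of the group built so far. By Lemma 2.1(4), $\gamma_0$ has infinite order in every simple factor. So if $\mathfrak s\ne\mathfrak g$, then $\mathfrak s$ is not an ideal. In that case choose the next generator outside the normalizer of $\mathfrak s$, which increases $\dim\mathfrak s$. The finished ladder has Zariski-dense holonomy.

All its boundary curves are $C_1\varepsilon$-loops. Take four copies of it, cap all their boundary curves, and apply Lemma 2.3. This gives an admissible surface. Apply Theorem 7.1 to a component containing a copy of the ladder. A lift of a port is the required geodesic. ∎

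**Proof of Theorem B.** Theorem 7.2 and Corollary 2.2 give a Zariski-dense surface subgroup with an equivariant $O(\varepsilon_0)$-Sullivan map $\xi$. For a triple with compact centralizer and small $\zeta$, a representation of a cocompact Fuchsian group with an equivariant $\zeta$-Sullivan map is Anosov, and that map is its limit map [KLM, Theorem C]. ∎

**Proof of Corollary C.** Use a principal triple. In rank one, Anosov subgroups are convex cocompact, which gives (2).

For (1), it suffices to show that the continuous, transverse map $\xi$ sends cyclically ordered quadruples to positive quadruples of flags. Then $\xi$ is positive, and the representation is Hitchin by [FG, Theorem 1.15].

Given distinct $x,z\in\partial\mathbb H^2$, choose $v\in H$ with $v(\infty)=x$ and $v(0)=z$. The quadruple $\xi(x),\xi(v(1)),\xi(z),\xi(v(-1))$ is a translate of a small perturbation of a fixed positive quadruple on $\xi_0$. So it is positive.

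This means that, in a suitable basis adapted to $\xi(x)$ and $\xi(z)$, we have $\xi(v(\pm1))\in U_{>0}^{\pm1}\xi(z)$. Here $U_{>0}$ is the totally positive unipotent semigroup fixing $\xi(x)$. These two sets are connected components of the set of flags transverse to both $\xi(x)$ and $\xi(z)$ [Lu, Proposition 8.14]. Hence they contain the images of the two open arcs between $x$ and $z$, as required. ∎

## 8. Non-uniform lattices of higher rank

By Theorem B, it remains to prove Theorem A for non-uniform lattices of higher rank. By Margulis's arithmeticity theorem [Ma], such a $\Gamma$ is commensurable with $\mathbf G(\mathbb Z)$, where $\mathbf G$ is an adjoint, $\mathbb Q$-simple, $\mathbb Q$-isotropic group with $\mathbf G(\mathbb R)^0=G$. We find a closed surface in a subgroup and then bend it.

**Lemma 8.1.** *There is a $\mathbb Q$-homomorphism $j:\mathbf G_1\to\mathbf G$, with finite kernel and with $j(-1)=1$, where either*

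1. *$\mathbf G_1=\mathrm{SL}_1(\mathcal A)$ for an indefinite quaternion division algebra $\mathcal A$ over $\mathbb Q$, or*
2. *$\mathbf G_1=\mathrm{Res}_{K/\mathbb Q}\mathrm{SL}_2$ with $[K:\mathbb Q]\ge3$.*

*Proof.* Let $\Phi$ be the $\mathbb Q$-root system, which is irreducible. Let $\tilde{\mathbf G}$ be the simply connected cover of $\mathbf G$.

Every nonzero rational $e_\alpha\in\mathfrak g_\alpha$ lies in a rational triple $(e_\alpha,\alpha^\vee,f_\alpha)$. Indeed, the graded Jacobson–Morozov lemma gives a triple with $f_\alpha\in\mathfrak g_{-\alpha}$. Its middle element is split and centralizes the maximal split torus, so it lies in the Lie algebra of that torus. It is orthogonal to $\ker\alpha$, so it equals $\alpha^\vee$. In particular, each $\alpha^\vee$ is a cocharacter of $\tilde{\mathbf G}$.

*Suppose $\Phi\ne A_1,B_2$.* If $\Phi$ is not reduced, choose $\alpha$ with $2\alpha\in\Phi$ and use the triple above, noting that $\alpha^\vee=2(2\alpha)^\vee$. Otherwise there are roots $\alpha,\alpha'$ of equal length, at angle $2\pi/3$, with $\alpha-\alpha'\notin\Phi$. Use the triple
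$$\big(e_\alpha+e_{\alpha'},\ 2(\alpha^\vee+\alpha'^\vee),\ 2(f_\alpha+f_{\alpha'})\big).$$
In both cases the middle element is twice a cocharacter. So we obtain a $\mathbb Q$-embedding $\mathrm{PGL}_2\to\tilde{\mathbf G}$.

An indefinite quaternion division algebra $\mathcal A$ defines a class in $H^1(\mathbb Q,\mathrm{PGL}_2)$ that is trivial over $\mathbb R$. The map $H^1(\mathbb Q,\tilde{\mathbf G})\to H^1(\mathbb R,\tilde{\mathbf G})$ is injective by the Hasse principle [PR, Theorem 6.6]. So the class becomes a coboundary in $\tilde{\mathbf G}$. Conjugating by an element that trivializes it gives a $\mathbb Q$-embedding $\mathrm{PGL}_1(\mathcal A)\to\tilde{\mathbf G}$. This is case (1).

*Suppose $\Phi=B_2$.* By [BT, Théorème 7.2], $\mathbf G$ has a split subgroup with the same maximal split torus and the same roots. This gives a homomorphism $\mathrm{Sp}_4\to\mathbf G$ that kills $-1$. Restrict it to $\mathrm{Res}_{K/\mathbb Q}\mathrm{SL}_2\subset\mathrm{Sp}_4$, for a quadratic field $K$.

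*Suppose $\Phi=A_1=\{\pm\alpha\}$.* Then $\dim\mathfrak g_\alpha>1$, since $\mathfrak g\ne\mathfrak{sl}_2$. By Tits's construction [Ti], the product $x\circ y=\frac12[[x,f_\alpha],y]$ makes $\mathfrak g_\alpha(\mathbb Q)$ a Jordan algebra $\mathcal J$ with unit $e_\alpha$. Moreover $\mathfrak g(\mathbb Q)=(\mathfrak{sl}_2\otimes\mathcal J)\oplus\mathfrak d$, where $\mathfrak d$ is spanned by the commutators of multiplication operators. The $\mathfrak d$-component of $[a\otimes x,b\otimes y]$ is a multiple of the commutator of the multiplications by $x$ and $y$.

Each nonzero $x\in\mathcal J$ lies in a triple with middle element $\alpha^\vee$, so it is invertible. For $x\notin\mathbb Qe_\alpha$, the associative algebra $K=\mathbb Q[x]$ is therefore a field different from $\mathbb Q$. Its multiplication operators commute, so $\mathfrak{sl}_2\otimes K$ is a subalgebra. This gives a homomorphism $\mathrm{Res}_{K/\mathbb Q}\mathrm{SL}_2\to\mathbf G$. It kills $-1$, because $\operatorname{ad}\alpha^\vee$ has eigenvalues $0,\pm2$.

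In the last two cases we are done if $[K:\mathbb Q]\ge3$. If $K$ is quadratic, let $\mathcal A$ be ramified at exactly two primes, both inert in $K$. Then $K$ splits $\mathcal A$, and we restrict to $\mathrm{SL}_1(\mathcal A)$. ∎

**Proof of Theorem A.** Use the triple coming from $\mathrm{SL}_1(\mathcal A)(\mathbb R)$ in case (1), and from the diagonal $\mathrm{SL}_2$ in case (2). It is even, because $j(-1)=1$. Take $\varepsilon_0$ so small that Corollary 2.2 holds for this triple in $G$. Write $\mathbf G'=j(\mathbf G_1)$, with Lie algebra $\mathfrak g'$.

*The initial surface.* We claim that there is a closed $\varepsilon_0$-surface $S$ in $\Gamma$ whose holonomy is Zariski dense in $\mathbf G'$. We also require a simple closed geodesic $c$ whose holonomy $w$ is conjugate in $\mathbf G'(\mathbb R)$ to some $a_T$.

In case (1), take a cocompact arithmetic Fuchsian group, with $u$ constant.

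In case (2), apply Theorem 7.2 to $\mathrm{PSL}_2(\mathcal O_K)$, with a sufficiently small constant in place of $\varepsilon_0$. As the loop, use the closed orbit of a hyperbolic element of $\mathrm{PSL}_2(\mathbb Z)$. The group $\mathbf G'(\mathbb R)^0$ contains $H$ and is a finite cover of its adjoint group. So $u$ lifts to it, and $\rho$ lifts by the formula $u(\lambda p)=\rho(\lambda)u(p)\lambda^{-1}$. A finite cover of the surface has holonomy in $\Gamma$ and the required property. This proves the claim.

After a further finite cover, we may assume that $c$ is non-separating.

*The bending elements.* Let $\mathbf Z$ be the identity component of the centralizer of $w$. It is a $\mathbb Q$-group. Every irreducible even $\mathfrak{sl}_2$-module is generated by its zero weight space, so $\operatorname{Lie}(\mathbf Z)$ and $\mathfrak g'$ generate $\mathfrak g$. The subalgebra generated by all $\mathrm{Ad}(t)\mathfrak g'$, for $t\in\mathbf Z$, is normalized by both. It is therefore a nonzero rational ideal, and so it equals $\mathfrak g$.

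By real approximation [PR, Theorem 7.7], the rational points in any neighbourhood of $1$ in $\mathbf Z(\mathbb R)$ are Zariski dense in $\mathbf Z$. So any such neighbourhood contains $t_1,\dots,t_k\in\mathbf Z(\mathbb Q)$ such that the groups $t_i\mathbf G't_i^{-1}$ generate $\mathbf G$.

Fix an annular neighbourhood of $c$, and consider its lift with holonomy $w$. For $t,t'\in\mathbf Z(\mathbb R)$ near $1$, interpolate across it from $tu$ to $t'u$ using a short path in $\mathbf Z(\mathbb R)$. The path commutes with $w$, so this frames the annulus with the same holonomy. It increases $\operatorname{Lip}(u)$ by $O_S(d(t,t'))$.

Choose the $t_i$ so close to $1$ that these interpolations keep $\operatorname{Lip}(u)<\varepsilon_0$. The same bound then holds on every cover of the annulus.

*The bent surface.* The $t_i$ commensurate $\Gamma$. So there is a finite cover $S_1\to S$ with $t_i\rho(\pi_1S_1)t_i^{-1}\subset\Gamma$ for all $i$. Let $c_1\subset S_1$ be a lift of $c$ whose holonomy is a power of $w$. It is non-separating.

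Cut $S_1$ along $c_1$, and glue $m$ copies in a row to form a surface $\Sigma$. For large $m$, the group $\rho(\pi_1\Sigma)$ is Zariski dense in $\mathbf G'$. Indeed, as the row grows in both directions, these groups exhaust a normal subgroup of $\rho(\pi_1S_1)$. The identity components of their Zariski closures therefore stabilize to a nontrivial normal $\mathbb Q$-subgroup of $\mathbf G'$, which must be $\mathbf G'$.

Glue $k$ copies of $\Sigma$ in a cycle. Frame the $i$-th copy by $t_iu$, and interpolate at the seams as above. The result is a closed $\varepsilon_0$-surface in $\Gamma$. Its holonomy is injective by Corollary 2.2.

The image contains the groups $\gamma_it_i\rho(\pi_1\Sigma)t_i^{-1}\gamma_i^{-1}$. Here $\gamma_1=1$ and $\gamma_{i+1}=\gamma_it_i\rho(\lambda)t_i^{-1}$, where $\lambda\in\pi_1S_1$ carries a lift of one boundary curve of $\Sigma$ to a lift of the other. By induction on $i$, the Zariski closure of the image contains $\gamma_i$ and $t_i\mathbf G't_i^{-1}$. Hence it is $\mathbf G$. ∎
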